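\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ini}{in}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\N}{\mathbb N}

\title[$\ell^2$-approximation by rational representations]{A short proof of $\ell^2$-approximation by rational representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Guerrero S\'anchez and Souza proved that, for a subgroup of type $FP_\infty$ of a central quotient of $\SL_2(\C)^n$, the normalized dimensions of cohomology with coefficients of highest weight $\lambda$ converge to twisted $\ell^2$-Betti numbers. They obtained the error term $O(1/\min\lambda_i)$ for a subgroup of finite index. We give a short proof that uses neither Fu's theorem nor the work of Ardakov and Wadsley. The main estimate follows from Taylor's formula, the Stone--Weierstrass theorem and the Leibniz rule. The proof gives the error term for the group itself and extends to every semisimple group, as Guerrero S\'anchez and Souza conjectured.
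\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected semisimple algebraic group over $\C$ with centre $Z$. Let $W_\lambda$ be its irreducible representation of highest weight $\lambda=\sum_{i=1}^n\lambda_i\omega_i$, where the $\omega_i$ are the fundamental weights, and put
\[
m(\lambda)=1+\min_i\lambda_i .
\]
If $A$ is an $r\times s$ matrix over a ring acting on a finite-dimensional space $V\ne0$, put
\[
\rk_V A=\frac{\operatorname{rank}(A\colon V^s\to V^r)}{\dim V}.
\]

Let $\Gamma\le G$, let $\chi$ be a character of $Z_\Gamma=Z\cap\Gamma$, and let $\phi\colon\Gamma\to\C$ be its extension by zero. Let $e_\chi=|Z_\Gamma|^{-1}\sum_{\zeta\in Z_\Gamma}\chi(\zeta)^{-1}\zeta$. Kionke's $\phi$-rank \cite{Ki} of a matrix $A$ over $\C[\Gamma]$ is
\[
\rk_\phi A=|Z_\Gamma|\,\rk_\Gamma(Ae_\chi),
\]
where $\rk_\Gamma$ is the von Neumann rank. If $\Gamma$ is of type $FP_\infty$ over $\C$, choose a resolution of $\C$ by free left modules $\C[\Gamma]^{r_i}$, whose differentials are right multiplication by $r_i\times r_{i-1}$ matrices $A_i$, with $A_0=0$. Then
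\[
b_i^\phi(\Gamma)=r_i-\rk_\phi A_i-\rk_\phi A_{i+1}.
\]
When $Z_\Gamma=1$ this is the usual $\ell^2$-Betti number.

\begin{mainthm}\label{A}
For every matrix $A$ over $\C[\Gamma]$ there is a constant $C$ such that
\[
|\rk_{W_\lambda}A-\rk_\phi A|\le C/m(\lambda)
\]
whenever $Z_\Gamma$ acts on $W_\lambda$ by $\chi$.
\end{mainthm}

\begin{mainthm}\label{B}
Let $\Gamma\le G$ be of type $FP_\infty$ over $\C$. For every $i$ there is a constant $C$ such that
\[
\left|\frac{\dim H^i(\Gamma,W_\lambda)}{\dim W_\lambda}-b_i^\phi(\Gamma)\right|\le \frac{C}{m(\lambda)}
\]
whenever $Z_\Gamma$ acts on $W_\lambda$ by $\chi$.
\end{mainthm}

Theorem~\ref{B} follows at once from Theorem~\ref{A}. Indeed, $H^*(\Gamma,W)$ is the cohomology of the complex with differentials $A_i\colon W^{r_{i-1}}\to W^{r_i}$, so
\[
\dim H^i(\Gamma,W)/\dim W=r_i-\rk_WA_i-\rk_WA_{i+1}.
\]

\subsection*{Previous results}
For congruence subgroups of $\SL_2$ over number fields that are not totally real, Marshall \cite{Ma} and Hu \cite{Hu} proved power savings over the trivial bound for cohomology in growing weight. Fu \cite{Fu} obtained the saving $1/\min\lambda_i$.

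Guerrero S\'anchez and Souza conjectured Theorems~\ref{A} and~\ref{B} \cite[Conjectures 2.5 and 1.2]{GS}. Their main theorem \cite[Theorems 1.3 and 6.1]{GS} treats central quotients of $\SL_2(\C)^n$. It gives convergence as $m(\lambda)\to\infty$ for $\Gamma$, and the error term for a subgroup of finite index.

Their proof, the only one I know of, has two substantial parts. The first is Fu's bound for the kernel of an element of an Iwasawa algebra on $W_\lambda$. That bound rests on the microlocalisation of Ardakov and Wadsley \cite{AW1}, on the injectivity of the Iwasawa algebra into each central reduction of a completed enveloping algebra \cite{Fu,AW2}, and on a count with Poincar\'e--Birkhoff--Witt filtrations. The second part passes from a subgroup of finite index to $\Gamma$. It uses von Neumann factors, affiliated operators and $*$-regular closures, and it loses the error term.

A kernel bound for symplectic groups, related to Fu's and expressed in terms of $\|\lambda\|$, appears in the recent preprint \cite{CK}.

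\subsection*{What is new}
We replace both parts by short direct arguments.

Section~\ref{sec-kernel} proves the kernel bound from scratch. An element of the Iwasawa algebra is a measure, and it acts on polynomials as a differential operator whose coefficients are moments of that measure. The coefficients tend to zero, and by Stone--Weierstrass they do not all vanish. The operator therefore has a dominant term of bounded order, which forces its kernel to be small.

Section~\ref{sec-matrices} deals with matrices and with finite index in one step, using Wedderburn's theorem. This step keeps the error term.

Sections~\ref{sec-inputs}--\ref{sec-proof} give the complete proof for central quotients of $\SL_2(\C)^n$. This is the main theorem of \cite{GS}, strengthened by removing the passage to finite index. Section~\ref{sec-general} checks that the same proof works for every $G$.

Several ideas are borrowed. The comparison of von Neumann ranks with ranks over an Iwasawa algebra follows \cite{FL,BLLS,GS}. The reduction to a single element and the use of compactness of the space of $p$-adic weights appear in \cite{Fu}. Step 2 of Proposition~\ref{key} is a form of the faithfulness theorem of \cite{AW2}, with a different proof. Lemma~\ref{harris} is a case of a theorem of Harris \cite{Ha}, and Lemma~\ref{simple} is a variant of the primeness theorem of Ardakov and Brown \cite{AB}. All of these steps are proved below.

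\section{Classical inputs and notation}\label{sec-inputs}

Besides textbook algebra, we use four published results. The first three are also used in \cite{GS}.

\smallskip
\noindent\textbf{Cassels' embedding theorem} \cite{Ca}. \emph{Let $L$ be a finitely generated field of characteristic zero and let $Y\subset L$ be finite. For infinitely many primes $p$ there is an embedding $L\to\Q_p$ that maps $Y$ into $\Z_p$.}

\smallskip
\noindent\textbf{Lazard's theorem} \cite[Theorem 7.24, Corollary 7.25]{DDMS}. \emph{Let $U$ be a uniform pro-$p$ group with minimal generating set $u_1,\dots,u_d$. Then $\Z_p[[U]]$ is a left and right Noetherian domain. The graded ring of $\F_p[[U]]$ for the powers of its augmentation ideal $\mathfrak m$ is the commutative polynomial ring $\F_p[X_1,\dots,X_d]$, where $X_i$ is the class of $u_i-1$.}

\smallskip
\noindent\textbf{L\"uck approximation} (\cite{Lu} over $\Q$, \cite{JZ} over $\C$). \emph{Let $\Gamma_1\ge\Gamma_2\ge\cdots$ be normal subgroups of finite index in a finitely generated group $\Gamma$, with trivial intersection. Then $\rk_{\C[\Gamma/\Gamma_k]}A\to\rk_\Gamma A$ for every matrix $A$ over $\C[\Gamma]$.}

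\smallskip
\noindent\textbf{The non-archimedean Stone--Weierstrass theorem} \cite{Ka}. \emph{Let $X$ be a profinite space and $K$ a complete non-archimedean valued field. A $K$-subalgebra of $C(X,K)$ that contains $1$ and separates points is uniformly dense.}

\smallskip
For Theorem~\ref{B} in the case of $\SL_2^n$ and its quotients, L\"uck's original theorem suffices: the resolution can be chosen over $\Q$, and central characters take values $\pm1$.

In Sections~\ref{sec-kernel} and~\ref{sec-matrices}, $G=\SL_2^n$, $Z=\{\pm1\}^n$, $p$ is an odd prime, and $W_\lambda$ is taken over $\Q_p$. Put
\[
H=G(\Z_p),\qquad U_k=\ker\bigl(H\to G(\Z/p^k)\bigr),\qquad U=U_1,\qquad \Lambda=\Z_p[[U]].
\]
We use the following standard facts, in which $d=\dim G$.
\begin{itemize}
\item[(U1)] $U$ is uniform of dimension $d$, and $U/U_k$ has order $p^{(k-1)d}$ and exponent $p^{k-1}$.
\item[(U2)] $U\cap Z=1$, and $UZ$ is the kernel of the conjugation action of $H$ on $U/U_2$.
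\end{itemize}
Fact (U2) holds because $U/U_2\cong\mathfrak{sl}_2(\F_p)^n$ and only scalar matrices commute with $\mathfrak{sl}_2(\F_p)$.

An element $x\in\Lambda=\varprojlim\Z_p[U/U_k]$ is a $\Z_p$-valued measure on $U$. A continuous map $\psi$ from $U$ to a $p$-adic Banach space has an integral $\int\psi\,dx$, the limit of its Riemann sums, of norm at most $\sup\|\psi\|$. The action of $x$ on a finite-dimensional continuous representation of $U$ is $xv=\int gv\,dx(g)$.

\section{The kernel of one element}\label{sec-kernel}

Let $z=(z_1,\dots,z_N)$. For now $N=n$; in Section~\ref{sec-general}, $N$ will be the number of positive roots. Let $R=\Z_p\langle z\rangle$ be the ring of power series over $\Z_p$ whose coefficients tend to zero. Give $R[1/p]$ the Gauss norm $\|\cdot\|$, the largest absolute value of a coefficient. Partial derivatives do not increase this norm.

Realize $W_\lambda$ as the space of $f\in\Q_p[z]$ of degree at most $\lambda_i$ in each $z_i$. An element $g$ with components $\left(\begin{smallmatrix}a_i&b_i\\c_i&d_i\end{smallmatrix}\right)$ acts by
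\[
(gf)(z)=\prod_{i=1}^n(a_i+c_iz_i)^{\lambda_i}\cdot f\Bigl(\frac{b_1+d_1z_1}{a_1+c_1z_1},\dots,\frac{b_n+d_nz_n}{a_n+c_nz_n}\Bigr).
\]
We need only two evident features of this formula.
\begin{itemize}
\item[(M1)] There are continuous maps $g\mapsto j_g\in(1+pR)^n$ and $g\mapsto\delta_g\in(pR)^N$ on $U$, independent of $\lambda$, such that
\[
gf=j_g^\lambda\cdot f(z+\delta_g),\qquad\text{where } j_g^\lambda=\textstyle\prod_i j_{g,i}^{\lambda_i}.
\]
\item[(M2)] The map $g\mapsto\delta_g$ is injective on $U$.
\end{itemize}

Let $t=(t_1,\dots,t_N)$ be new indeterminates, and let $K$ be the completion of $\Q_p(t)$ for the Gauss norm. We regard $t\in K^N$ as a generic point. It satisfies
\begin{equation}\label{generic}
|P(t)|=\|P\|\qquad\text{for all }P\in R[1/p].
\end{equation}
We use multi-index notation, and $\prec$ is the lexicographic order on $\N^N$.

\begin{prop}\label{key}
Let $0\ne x\in\Lambda$. There is an integer $c$ with the following property. For every $\lambda$ there is $\nu\in\N^N$ with $|\nu|\le c$ such that $xf\ne0$ for every nonzero $f\in K\otimes W_\lambda\subset K[z]$ divisible by $(z-t)^\nu$.
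\end{prop}

\begin{proof}
\emph{Step 1: $x$ is a differential operator.} By (M1) and Taylor's formula,
\begin{equation}\label{taylor}
xf=\sum_{\alpha\in\N^N}P_{\lambda,\alpha}\,\partial^\alpha f,
\qquad
P_{\lambda,\alpha}=\frac1{\alpha!}\int j_g^\lambda\,\delta_g^\alpha\,dx(g)\in R[1/p].
\end{equation}
The sum is finite because $f$ is a polynomial. By linearity, the identity holds for $f\in K\otimes W_\lambda$. Since $\delta_g\in(pR)^N$ and $v_p(\alpha!)\le|\alpha|/(p-1)\le|\alpha|/2$, we have
\begin{equation}\label{decay}
\|P_{\lambda,\alpha}\|\le p^{-|\alpha|/2}.
\end{equation}
Every $j\in1+pR$ satisfies $j^{p^k}\equiv1\pmod{p^{k+1}}$. Hence $j_g^\lambda$ and $P_{\lambda,\alpha}$ extend continuously to all $\lambda\in\Z_p^n$, and \eqref{decay} still holds. It follows that
\[
M(\lambda)=\max_\alpha\|P_{\lambda,\alpha}\|
\]
is a continuous function on $\Z_p^n$.

\smallskip
\emph{Step 2: the operator has a dominant term of bounded order.} Suppose that $M(\lambda)=0$ for some $\lambda\in\Z_p^n$. Evaluating the coefficients $P_{\lambda,\alpha}$ at $t$ gives
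\[
\int j_g^\lambda(t)\,F(\delta_g(t))\,dx(g)=0\qquad\text{for every polynomial $F$ over $K$.}
\]
By (M2) and \eqref{generic}, the functions $g\mapsto F(\delta_g(t))$ separate the points of $U$. By Stone--Weierstrass they are dense in $C(U,K)$. They remain dense after multiplication by the function $g\mapsto j_g^\lambda(t)$, which is a unit of $C(U,K)$. So every continuous function has integral zero, and $x=0$, a contradiction.

Thus $M>0$ on the compact space $\Z_p^n$, and there is an integer $c$ with $M(\lambda)\ge p^{-c/2}$ for all $\lambda$. Now fix a dominant weight $\lambda$ and write $P_\alpha=P_{\lambda,\alpha}$ and $M=M(\lambda)$. By \eqref{decay}, every $\alpha$ with $\|P_\alpha\|=M$ has $|\alpha|\le c$. Let $\nu$ be the lexicographically \emph{largest} such index.

\smallskip
\emph{Step 3: the dominant term cannot cancel.} Let $0\ne f\in K\otimes W_\lambda$ be divisible by $(z-t)^\nu$. Put $M'=\max_\beta|\partial^\beta f(t)|>0$, and let $\beta$ be the lexicographically \emph{smallest} index attaining this maximum. Divisibility forces $\beta=\nu+\gamma$ with $\gamma\in\N^N$. By \eqref{taylor} and the Leibniz rule,
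\[
\partial^\gamma(xf)(t)=\sum_\alpha\sum_{\eta\le\gamma}\binom{\gamma}{\eta}\,(\partial^{\gamma-\eta}P_\alpha)(t)\,(\partial^{\alpha+\eta}f)(t),
\]
where $\eta\le\gamma$ is meant componentwise. By \eqref{generic}, the term $(\alpha,\eta)=(\nu,\gamma)$ has absolute value $MM'$. Any other term has absolute value at most $\|P_\alpha\|\,|\partial^{\alpha+\eta}f(t)|$, and this is less than $MM'$:
\begin{itemize}
\item if $\alpha\succ\nu$, then $\|P_\alpha\|<M$;
\item if $\alpha\preceq\nu$, then $\alpha+\eta\prec\beta$, so $|\partial^{\alpha+\eta}f(t)|<M'$.
\end{itemize}
By the ultrametric inequality the sum is nonzero. Hence $xf\ne0$.
\end{proof}

\begin{cor}\label{kernel}
If $0\ne x\in\Lambda$, then $1-\rk_{W_\lambda}x=O(1/m(\lambda))$.
\end{cor}

\begin{proof}
The rank does not change when we extend scalars to $K$. The polynomials $(z-t)^\beta$ with $0\le\beta_i\le\lambda_i$ form a basis of $K\otimes W_\lambda$. By Proposition~\ref{key}, $x$ is injective on the span of those with $\beta\ge\nu$. The others form a proportion at most $\sum_i\nu_i/(\lambda_i+1)\le c/m(\lambda)$ of the basis.
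\end{proof}

\section{From one element to all matrices}\label{sec-matrices}

Given $0\ne y\in\Lambda$, divide $y$ by the largest possible power of $p$, reduce modulo $p$, and take the leading form for the $\mathfrak m$-adic filtration. Call the result $\ini(y)$. It is a nonzero element of $\F_p[X_1,\dots,X_d]$. As this ring is a domain,
\[
\ini(yy')=\ini(y)\ini(y').
\]
The map $u\mapsto u-1$ identifies the Frattini quotient $U/U_2$ with $\mathfrak m/\mathfrak m^2$. So for $u\in U\smallsetminus U_2$, the form $\ini(u-1)$ is the class of $u$ in $U/U_2$.

We first prove the analogue of Corollary~\ref{kernel} for finite quotients.

\begin{lem}\label{harris}
If $0\ne x\in\Lambda$, then $1-\rk_{\Q_p[U/U_k]}x=O(p^{-k})$.
\end{lem}

\begin{proof}
We may assume $x\notin p\Lambda$. Put $q=p^{k-1}$ and $\Omega=\F_p[U/U_k]$, so that $\dim\Omega=q^d$. Reduction modulo $p$ cannot increase rank, so it suffices to show that $\dim\Omega/x\Omega=O(q^{d-1})$.

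In $\Omega$ we have $(u_i-1)^q=u_i^q-1=0$. Hence the graded module of $\Omega/x\Omega$ is a quotient of
\[
\F_p[X_1,\dots,X_d]/(\ini(x),X_1^q,\dots,X_d^q).
\]
Let $X^\mu$ be the lexicographically leading monomial of $\ini(x)$. This ring is spanned by the monomials that have all exponents below $q$ and are not divisible by $X^\mu$. There are at most $|\mu|q^{d-1}$ of them.
\end{proof}

Fix a character $\chi\colon Z\to\Z_p^\times$ and a transversal $T\ni1$ of $UZ$ in $H$. Since $U\cap Z=1$,
\[
S:=\Z_p[[H]]/(\zeta-\chi(\zeta):\zeta\in Z)=\bigoplus_{g\in T}\Lambda g.
\]
Multiplication in $S$ is given by the rules $gy={}^gy\,g$ and $gg'=\tau(g,g')g''$. Here $y\in\Lambda$, ${}^gy=gyg^{-1}$, $g,g',g''\in T$ and $\tau(g,g')\in\Lambda^\times$.

Being a Noetherian domain, $\Lambda$ has a division ring $D$ of left and right fractions. Automorphisms of $\Lambda$ extend uniquely to $D$, so the same rules define a ring
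\[
Q=\bigoplus_{g\in T}Dg\supset S.
\]

\begin{lem}\label{simple}
The ring $Q$ is simple Artinian.
\end{lem}

\begin{proof}
It is Artinian because it has finite dimension over $D$. In a nonzero ideal, choose a nonzero element $w=\sum w_gg$ with as few terms as possible. After multiplying by units, we may assume $w_1=1$. For $y\in\Lambda$, the element $yw-wy$ has fewer terms than $w$, so it is zero. Thus $yw_g=w_g\,{}^gy$ for all $g\in T$.

Suppose $w_g\ne0$, and write $w_g=a^{-1}b=b'a'^{-1}$ with nonzero $a,b,a',b'\in\Lambda$. Then
\[
a\,y\,b'=b\;{}^gy\;a'\qquad\text{for all }y\in\Lambda.
\]
Apply $\ini$ and compare with the case $y=1$. Since $\F_p[X_1,\dots,X_d]$ is a commutative domain, we get $\ini({}^gy)=\ini(y)$ for all $y\ne0$. Taking $y=u-1$ shows that $g$ acts trivially on $U/U_2$. By (U2), $g=1$. Hence $w=1$, and the ideal is $Q$.
\end{proof}

\begin{prop}\label{transfer}
For every matrix $A$ over $S$ there is a number $r(A)$ with the following property. Let $(V_i)$ be any family of nonzero finite-dimensional continuous $\Q_p$-representations of $H$ on which $Z$ acts by $\chi$, and let $\varepsilon_i>0$. If
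\[
1-\rk_{V_i}x=O(\varepsilon_i)\quad\text{for each nonzero }x\in\Lambda,
\]
then $\rk_{V_i}A=r(A)+O(\varepsilon_i)$.
\end{prop}

\begin{proof}
By Lemma~\ref{simple} and Wedderburn's theorem, $Q$ is a ring of $\ell\times\ell$ matrices over a division ring. So every exact sequence of $Q$-modules splits, and the sum of $\ell$ copies of any finitely generated $Q$-module is free. In particular, the kernel, image and cokernel of the block diagonal matrix $A^{\oplus\ell}$ are free. Hence there are invertible matrices $B,B'$ over $Q$ and an integer $h$ with
\begin{equation}\label{normal}
B\,A^{\oplus\ell}B'=\begin{pmatrix}I_h&0\\0&0\end{pmatrix}.
\end{equation}
Put $r(A)=h/\ell$. This number does not depend on the family $(V_i)$.

Let $E$ be the quotient of $\prod_i\End(V_i)$ by the two-sided ideal of families $(Y_i)$ with $\rk_{V_i}Y_i=O(\varepsilon_i)$. An endomorphism of $V_i$ can be made invertible by adding one whose rank is its nullity. So, by hypothesis, the natural map $\theta\colon S\to E$ sends each nonzero element of $\Lambda$ to a unit. Therefore $\theta|_\Lambda$ extends uniquely to $D$. By uniqueness, the identity $\theta({}^gy)=\theta(g)\theta(y)\theta(g)^{-1}$ persists for $y\in D$. Thus $\theta$ extends to a ring homomorphism $Q\to E$.

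Apply $\theta$ to \eqref{normal}, and lift $\theta(B)$ and $\theta(B')$ to families of matrices $B_i$ and $B_i'$ over $\End(V_i)$. These have nullity $O(\varepsilon_i\dim V_i)$, since they are invertible over $E$. They also satisfy \eqref{normal} up to an error of rank $O(\varepsilon_i\dim V_i)$. Taking ranks gives $\ell\rk_{V_i}A=h+O(\varepsilon_i)$.
\end{proof}

\section{Proof of Theorem~\ref{A} for central quotients of $\SL_2^n$}\label{sec-proof}

\emph{Reduction to the simply connected group.} The number $\rk_\phi A$ is the mass of $(0,\infty)$ under the spectral measure of $A^*A$ for the trace $\phi$. This measure has compact support, so it is determined by its moments $\sum_i\phi\bigl(((A^*A)^k)_{ii}\bigr)$.

Let $\pi\colon\tilde G\to G$ be the simply connected cover, and let $\tilde Z$ be its centre. Lift $A$ to a matrix $\tilde A$ over $\C[\pi^{-1}\Gamma]$, and let $\tilde\Gamma$ be generated by $\tilde Z$ and the support of $\tilde A$. Given $\lambda$ as in the theorem, let $\tilde\chi$ be the character of $\tilde Z$ on $W_\lambda$, and let $\tilde\phi$ be its extension by zero to $\tilde G$. Then $\tilde\phi=\phi\circ\pi$ on $\pi^{-1}\Gamma$. Hence the moments agree, and $\rk_{\tilde\phi}\tilde A=\rk_\phi A$, where the left side is computed in $\tilde\Gamma$. Also, $\tilde A$ and $A$ act in the same way on $W_\lambda$.

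There are only finitely many $\tilde\chi$. We may therefore assume that $G$ is simply connected, that $\Gamma$ is finitely generated, and that $Z\le\Gamma$.

\smallskip
\emph{Passage to $\Q_p$.} Let $Y$ consist of the matrix entries of a finite symmetric generating set of $\Gamma$, the coefficients of $A$, and the values of $\chi$. Let $L=\Q(Y)$. By Cassels' theorem, we can embed $L$ in $\Q_p$ with $Y\subset\Z_p$ and $p\nmid2|Z|$. Then $\Gamma\le H$, and $A$ gives a matrix over $S$. The spaces $W_\lambda$ and the regular representations of finite quotients of $\Gamma$ are defined over $L$. So ranks on them are the same over $\C$ and over $\Q_p$.

\smallskip
\emph{Two applications of Proposition~\ref{transfer}.} First take the family of all $W_\lambda$ with central character $\chi$. By Corollary~\ref{kernel},
\[
\rk_{W_\lambda}A=r(A)+O(1/m(\lambda)).
\]

Next take the family $V_k=e_\chi\Q_p[H/U_k]$. Since $U\cap Z=1$, the space $V_k$ has dimension $|H/U_k|/|Z|$ and is free over $\Q_p[U/U_k]$. By Lemma~\ref{harris}, $\rk_{V_k}A\to r(A)$.

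Finally put $\Gamma_k=\Gamma\cap U_k$. As $\Q_p[H/U_k]$ is free over $\Q_p[\Gamma/\Gamma_k]$, L\"uck approximation gives
\[
\rk_{V_k}A=|Z|\rk_{\C[\Gamma/\Gamma_k]}(Ae_\chi)\longrightarrow|Z|\rk_\Gamma(Ae_\chi)=\rk_\phi A.
\]
Hence $r(A)=\rk_\phi A$, and the theorem follows.\qed

\section{Other semisimple groups}\label{sec-general}

We used the group $\SL_2^n$ only for (U1), (U2), (M1), (M2) and the dimension count in Corollary~\ref{kernel}. We now verify these for any simply connected semisimple group $G$. We regard $G$ as a Chevalley group scheme, closed in a general linear group over $\Z$. As arranged in Section~\ref{sec-proof}, $p\nmid2|Z|$ and $Z\le H=G(\Z_p)$.

\subsection*{The congruence subgroups}
By smoothness, $U_k/U_{k+1}\cong\operatorname{Lie}(G_{\F_p})$, with $H$ acting by the adjoint representation. As $p$ is odd, the $p$-th power map induces isomorphisms $U_k/U_{k+1}\to U_{k+1}/U_{k+2}$. Together with $[U,U]\le U_2$, this gives (U1).

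The centre of $G$ is finite \'etale over $\Z_p$, so reduction maps $Z$ isomorphically onto the centre of $G_{\F_p}$. That centre is the kernel of the adjoint representation. This gives (U2).

\subsection*{The polynomial model}
Let $B^-$ be the negative Borel subgroup, and let $N$ be the number of positive roots. Let $u(z)=\prod_{i=1}^N x_{\alpha_i}(z_i)$ parametrize the positive unipotent subgroup by root subgroups. We use two textbook facts \cite[II.1, II.2, II.5]{Ja}. First, the map $(b,z)\mapsto b\,u(z)$ is an open immersion $B^-\times\mathbb A^N\to G$ over $\Z$, whose image is the big cell. Second, by the Borel--Weil theorem,
\[
W_\lambda=\{F\in\Q_p[G]: F(bg)=\lambda(b)F(g)\text{ for }b\in B^-\},
\]
with $G$ acting by right translation. We embed $W_\lambda$ in $\Q_p[z]$ by $F\mapsto F(u(z))$. The highest weight vector becomes $1$, and $W_\lambda W_\mu\subset W_{\lambda+\mu}$.

Let $g\in U$. The point $u(z)g\in G(R)$ is congruent to $u(z)$ modulo $p$. Every maximal ideal of $R$ contains $p$, so this point lies in the big cell:
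\[
u(z)g=b_g\,u(z+\delta_g),\qquad b_g\in B^-(R),\quad\delta_g\in R^N.
\]
This factorization is unique over each $R/p^kR$. So $b_g$ and $\delta_g$ modulo $p^k$ depend only on $g$ modulo $U_k$. In particular, they are continuous in $g$, with $b_g\equiv1$ and $\delta_g\equiv0\pmod p$. Thus (M1) holds with $j_{g,i}=\omega_i(b_g)$.

If $\delta_g=\delta_{g'}$, then $g'g^{-1}$ fixes the points $B^-u(z)$ with $z\in\Z_p^N$. These are Zariski dense in the flag variety. So $g'g^{-1}$ lies in every Borel subgroup, and hence in $Z\cap U=1$. This is (M2). Proposition~\ref{key} therefore holds for $G$, with the same proof.

\subsection*{The dimension count}
Let $\rho=\sum_i\omega_i$, and let $F_\rho\in W_\rho$ be the highest weight vector. Since $\rho$ is regular, $F_\rho$ vanishes on every Bruhat cell except the big cell, where it has no zeros. So for some $\kappa$, each of the functions $b\,u(z)\mapsto z_i$ becomes regular on $G$ after multiplication by $F_\rho^\kappa$. In the polynomial model, this says that $1,z_1,\dots,z_N\in W_{\kappa\rho}$.

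Let $x$, $c$ and $\nu$ be as in Proposition~\ref{key}, and put $k=c\kappa$. Then $(z-t)^\nu\in K\otimes W_{k\rho}$. If $m(\lambda)>k$, then $\lambda-k\rho$ is dominant, and $x$ is injective on
\[
(z-t)^\nu\,(K\otimes W_{\lambda-k\rho})\subset K\otimes W_\lambda .
\]
Every positive root $\alpha$ satisfies $\langle\lambda+\rho,\alpha^\vee\rangle\ge m(\lambda)\langle\rho,\alpha^\vee\rangle$. So Weyl's dimension formula gives
\[
\rk_{W_\lambda}x\ \ge\ \frac{\dim W_{\lambda-k\rho}}{\dim W_\lambda}
=\prod_{\alpha>0}\Bigl(1-\frac{k\langle\rho,\alpha^\vee\rangle}{\langle\lambda+\rho,\alpha^\vee\rangle}\Bigr)
\ \ge\ 1-\frac{Nk}{m(\lambda)}.
\]
If $m(\lambda)\le k$, the bound $\rk_{W_\lambda}x\ge1-Nk/m(\lambda)$ is trivial. This proves Corollary~\ref{kernel} for $G$. Sections~\ref{sec-matrices} and~\ref{sec-proof} now apply without change, and Theorems~\ref{A} and~\ref{B} follow for every connected semisimple group.\qed

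\end{document}
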